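\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mthm}{Main theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{Eulerian chaos for the Navier--Stokes equations\\ driven by finitely many Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
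\maketitle

\begin{abstract}
We study the two-dimensional Navier--Stokes equations on the round sphere, with no truncation, no Coriolis term and no deterministic force, driven by additive white noise acting on finitely many spherical harmonics. For every viscosity we find an open set of such noises for which the top Lyapunov exponent of the unique stationary measure is positive, and in fact as large as we wish.

The main tool is a change of variables on the tangent space. It turns the degenerate additive noise into a bounded multiplicative noise that couples neighbouring eigenspaces of the Laplacian, and this keeps tangent vectors from escaping to high frequencies. We also prove a quantitative bracket estimate for the pairing of a tangent vector with a non-adapted covector.\\[.5em]
\textbf{Keywords:} Lyapunov exponents, stochastic Navier--Stokes equations, degenerate noise, H\"ormander's condition.
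\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this article is to show that a Navier--Stokes flow driven by a finite-dimensional Wiener process can be chaotic. For parabolic SPDEs with such a noise, H\"ormander's bracket condition implies that the Malliavin matrix has dense range. This was proved for additive noise in \cite{HM06,HM11}, where it leads to unique ergodicity, and for multiplicative noise by Gerasimovi\v cs and Hairer \cite{GH}. These results do not say whether two nearby solutions driven by the same noise approach each other or separate exponentially fast. The second behaviour is the one expected of a turbulent fluid.

We consider the first example of \cite{GH}, the vorticity equation on the unit sphere, with additive noise:
\begin{equation}\label{e:NS}
d\omega=\nu\Delta\omega\,dt-B(\omega,\omega)\,dt+\sum_{\ell_k\le M}q_ke_k\,dW^k .
\end{equation}
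Here $\omega$ has mean zero, $B(a,b)=u_a\cdot\nabla b$, and $u_a$ is the divergence-free field with vorticity $a$. The $e_k$ are the usual real orthonormal spherical harmonics, $\ell_k\ge1$ is the degree of $e_k$, and the $W^k$ are independent Brownian motions. Write $J_{s,t}$ for the Jacobian of the solution map, acting on $L^2$. Our main result is the following.

\begin{mthm}
Let $\nu>0$ and $\lambda>0$. For every sufficiently large $M$ there is a non-empty open set of positive coefficients $(q_k)_{\ell_k\le M}$ for which \eqref{e:NS} has a unique stationary measure and, along the stationary solution,
\[
\lambda_1=\lim_{t\to\infty}\frac1t\log\|J_{0,t}\|>\lambda\qquad\text{almost surely.}
\]
\end{mthm}

Positive exponents are known for Galerkin truncations, by work of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS,BPS}. For the full equation, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved that $\lambda_1>-\infty$, and the Furstenberg--Khasminskii formula was obtained in \cite{LLL,PR}. These three articles work on the torus and force every mode. In \cite{PR}, both positivity for an SPDE and the control of tangent directions under degenerate noise are described as open. For deterministic forcing, horseshoes were recently constructed in \cite{Ch}, but they do not determine the exponent of the measure selected by a noise.

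The noises in the theorem are specially chosen, and $M$ is not explicit. We do not prove the conjecture that $\lambda_1>0$ for every fixed non-degenerate forcing as $\nu\to0$, and our proof does not apply to the flat torus.

The source of the growth is finite-dimensional. If one mode of degree one is forced with a large amplitude $A$, the fluid spends most of its time in rapid solid rotation. The other modes then become fast waves and only their resonant interactions survive, as in the work of Kuksin and Maiocchi \cite{KM} on the $\beta$-plane. One resonant triad found by Kartashova and L'vov \cite{KL} turns out to be isolated from all the others, and it is chaotic by \cite{BBPS}.

The difficulty is that $\lambda_1$ need not be lower semicontinuous. Averaging fails on rare time intervals, and a single such interval could move the growing vector into a decaying direction, or to an arbitrarily high frequency. We deal with this in two stages.

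First we let the noise act on all modes. Let $p$ be a solution of the backwards linearised equation, which depends on the future as in \cite{GH}, and let $v$ be a tangent vector. We show that $\scal{p,v}$ is unlikely to be smaller than a fixed power of $1/A$. A failure of averaging therefore costs less than any power of $A$, while failures have polynomially small frequency. This is a quantitative version of the continuity argument of Furstenberg and Kifer \cite{FK}.

Then we remove all but finitely many modes. This requires a bound on the frequency of $v$ that uses only finitely many of the $W^k$. The gap between consecutive eigenvalues of $\Delta$ on the sphere is of order $\ell$, which is also the size of the transport term, so the gap cannot be used directly. Weinstein's averaging method \cite{We} provides a bounded conjugation that removes the transport term up to a harmless skew part. The conjugation depends on the solution, so it creates a multiplicative noise. The resulting equation is of the kind studied by Hairer and Rosati \cite{HR}, and we adapt their spectral median. Conjugations that remove a drift were used in one space dimension in \cite{KZ1}.

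\textit{Outline of the article:}
Section~\ref{s:prelim} collects notation and a priori bounds. In Section~\ref{s:high} we bound the frequency of tangent vectors, for every viscosity and every noise that acts on the harmonics of degree two. Section~\ref{s:bracket} contains the estimate on $\scal{p,v}$. The resonant triad is studied in Section~\ref{s:triad} and the averaging is carried out in Section~\ref{s:avg}. The main theorem is proved in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

If $\omega$ solves \eqref{e:NS} with viscosity $1$, then $\nu\omega(\nu t)$ solves it with viscosity $\nu$ and coefficients $\nu^{3/2}q_k$. We therefore take $\nu=1$. We fix a large absolute constant $\alpha$ and set $s=\alpha-1$. It suffices that $s\ge k_0+r_0+8$, with $k_0$ and $r_0$ as in Lemmas~\ref{l:G} and~\ref{l:alg}.

\subsection{The nonlinearity}

Let $\HH$ be the space of $L^2$ functions of mean zero and let $\HH^r$ be the Sobolev space with norm $\|a\|_r=\|(-\Delta)^{r/2}a\|$. Let $E_\ell$ be the eigenspace of $-\Delta$ with eigenvalue $\mu_\ell=\ell(\ell+1)$. We write $\Pi_\ell$, $\Pi_{\le m}$, $\Pi_{>m}$ for the spectral projections and $\HH'=\Pi_{>1}\HH$. By Schur's lemma, a rotation-invariant quadratic form on $\HH$ has the form $\sum_\ell c_\ell\|\Pi_\ell v\|^2$.

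With $\{f,g\}=x\cdot(\nabla f\times\nabla g)$ we have $B(a,b)=\{\Delta^{-1}a,b\}$. Set $L_ab=B(a,b)+B(b,a)=L_ba$, so that
\begin{equation}\label{e:adj}
L_a^*p=\Delta^{-1}\{a,p\}-\{\Delta^{-1}a,p\}.
\end{equation}
If $\partial_i$ generates rotations about the $i$th axis, then
\[
\RR_i:=L_{2x_i}=(1+2\Delta^{-1})\partial_i .
\]
These operators are skew and commute with $\Delta$. We write $\RR=\RR_3$. Since $\scal{B(a,a),x_i}=0$, every $L_a$ takes values in $\HH'$.

Let $\zeta=x_1+ix_2$. Then $\zeta^\ell$ and $\zeta^{n-1}x_3$ are complex harmonics of degrees $\ell$ and $n$, the ratio $\|\zeta^{\ell+1}\|/\|\zeta^\ell\|$ is bounded below, and
\begin{equation}\label{e:hw}
\{\zeta^\ell,\zeta^{n-1}x_3\}=i\ell\,\zeta^{\ell+n-1}.
\end{equation}
We have $\scal{B(a,b),b}=0$ and the standard bounds, valid for $r\ge0$,
\begin{equation}\label{e:bil}
\begin{gathered}
|\scal{L_ab,b}|\lesssim\min\bigl(\|a\|_1\|b\|_1\|b\|,\ \|a\|_3\|b\|^2\bigr),\qquad
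\|L_ab\|_{s-1}\lesssim\|a\|_s\|b\|_s,\\
\|L_ab\|_{r-1}+\|L_a^*b\|_{r-1}\lesssim\|a\|_{r+3}\|b\|_r .
\end{gathered}
\end{equation}

\begin{rem}
Suppose that $M\ge3$ and all $q_k$ are positive. By \eqref{e:hw} with $n=2$, the constant brackets $L_ef$ with $e\in E_2$ and $f\in E_\ell$ span a space containing $E_{\ell+1}$ whenever $\ell\ge3$. Hence \eqref{e:NS} satisfies H\"ormander's condition in the form used in \cite[Sec.~8]{GH}.
\end{rem}

\subsection{A priori bounds}

We call $\sigma$ \emph{admissible} if $\sigma e_k=q_ke_k$ with $0\le q_k\le C_\sigma\ell_k^{-\alpha}$. For $A\ge0$, a cylindrical Wiener process $W$ and an independent Brownian motion $\beta$, consider
\begin{equation}\label{e:w}
d\xi=-2\xi\,dt+d\beta,\qquad dw=\bigl(\Delta w-A\xi\RR w-B(w,w)\bigr)dt+\sigma\,dW .
\end{equation}
Then $\omega=2A\xi x_3+w$ solves the Navier--Stokes equation with noise $2Ax_3\,d\beta+\sigma\,dW$. This noise is again diagonal, with a larger coefficient on the mode $x_3$. The Jacobian $J$ is the propagator of
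\begin{equation}\label{e:v}
\partial_tv=\Delta v-A\xi\RR v-L_wv ,
\end{equation}
and it preserves $\HH'$.

From now on $(\xi,w)$ denotes any stationary solution of \eqref{e:w}. Such solutions exist by the Krylov--Bogoliubov argument. Let $\GG_t$ be generated by the data at time $0$, the whole path of $\beta$, and $W$ up to time $t$. We set $\Theta(t)=A\int_0^t\xi$ and $\tilde w(t)=e^{\Theta(t)\RR}w(t)$.

\begin{lem}\label{l:mom}
The following bounds hold uniformly in $A$.
\begin{enumerate}
\item[(i)] There are $\eta,C>0$, depending only on an upper bound for $\|\sigma\|_{\HS}$, such that for $t\ge1$
\[
\E\exp\Bigl(\eta\sup_{[0,1]}\|w\|^2+\eta\int_0^1\|w\|_1^2\Bigr)\le C,\qquad
\E\bigl[e^{2\eta\|w(t)\|^2}\mid\GG_0\bigr]\le Ce^{\eta\|w(0)\|^2}.
\]
\item[(ii)] The variables $\sup_{[0,1]}\|w\|_s$, $\|\tilde w\|_{C^{1/3}([0,1],\HH)}$ and $\exp(\sup_{[0,1]}\|u_w\|_\infty)$ have moments of all orders, bounded in terms of $C_\sigma$.
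\end{enumerate}
\end{lem}

\begin{proof}
Since $\RR$ is skew,
\begin{equation}\label{e:ens}
d\|w\|^2+2\|w\|_1^2\,dt=\|\sigma\|_{\HS}^2\,dt+2\scal{w,\sigma\,dW},
\end{equation}
and (i) follows as in \cite[App.~A]{HM06}. The operator $e^{\Theta\RR}$ is unitary on every $\HH^r$. Conditionally on $\beta$, the stochastic convolution is therefore Gaussian, with moments in $C([0,1],\HH^s)$ that are bounded uniformly in $A$. We have $\|B(w,w)\|_{r-5/4}\lesssim\|w\|_r^2$ for $r\ge0$. The mild formulation and stationarity thus upgrade moments in $\HH^r$ to moments in $\HH^{r+1/2}$, until we reach $\HH^s$. The H\"older bound follows from the equation for $\tilde w$.

Finally, $\|u_{\Pi_\ell w}\|_\infty\lesssim\ell^{-1/2}\|\Pi_\ell w\|$. Splitting the sum at $\ell\approx2+\|w\|_1$ gives $\|u_w\|_\infty\le\eps\|w\|^2+C_\eps\log(2+\|w\|_1)$ for every $\eps>0$, which yields the last bound.
\end{proof}

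\subsection{The Dirichlet quotient}

For a non-zero solution of \eqref{e:v} starting in $\HH^1$, set $\Lambda(t)=\|v(t)\|_1^2/\|v(t)\|^2$. The next lemma is the classical argument for backward uniqueness \cite{BT}.

\begin{lem}\label{l:dir}
The solution $v$ never vanishes, $\Lambda$ is locally bounded, and
\begin{equation}\label{e:log}
\Bigl|\frac d{dt}\log\|v\|+\Lambda\Bigr|\lesssim\|w\|_s .
\end{equation}
If $\tau(1+\sup_{[t-\tau,t]}\|w\|_s^2)$ is small enough, then
\begin{equation}\label{e:convex}
\Lambda(t)\lesssim\tau^{-1}\Bigl(1+\log^+\frac{\|v(t-\tau)\|}{\|v(t)\|}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The term with $\RR$ contributes to neither $\|v\|$ nor $\|v\|_1$, so \eqref{e:log} follows from \eqref{e:bil}. With $g=(-\Delta-\Lambda)v$ we have
\[
\tfrac12\|v\|^2\Lambda'=-\|g\|^2-\scal{L_wv,g}\le\tfrac14\|L_wv\|^2 .
\]
Hence $\Lambda'\le C\|w\|_s^2\Lambda$, which gives the first two claims. Under the smallness assumption, $\Lambda\ge\Lambda(t)/2$ on $[t-\tau,t]$. Integrating \eqref{e:log} gives \eqref{e:convex}.
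\end{proof}

\section{The tangent process at high frequencies}\label{s:high}

In this section $A=0$, so that $w=\omega$. We prove the following bound.

\begin{thm}\label{t:high}
Let $\sigma$ be admissible, with $q_k\ge1/C_\sigma$ whenever $\ell_k=2$. Let $v(0)\in E_2\setminus\{0\}$ be deterministic. Then, for every $p\ge1$, $\sup_{t\ge0}\E\Lambda(t)^p$ is bounded by a constant depending only on $p$ and $C_\sigma$.
\end{thm}

By \eqref{e:log}, five Brownian motions are therefore enough to ensure that $\lambda_1>-\infty$.

\subsection{Removing the transport term}

The operator $D=(-\Delta+\frac14)^{1/2}$ is an elliptic pseudodifferential operator of order one, and it equals $\ell+\frac12$ on $E_\ell$. For an operator $Z$, set $Z(\theta)=e^{i\theta D}Ze^{-i\theta D}$ and
\[
\bar Z=\sum_\ell\Pi_\ell Z\Pi_\ell=\frac1{2\pi}\int_0^{2\pi}Z(\theta)\,d\theta,\qquad
Z^\sharp=\sum_{\ell\ne\ell'}\frac{\Pi_\ell Z\Pi_{\ell'}}{\ell-\ell'}=\frac i{2\pi}\int_0^{2\pi}(\theta-\pi)Z(\theta)\,d\theta .
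\]
Then $[D,Z^\sharp]=Z-\bar Z$. By Egorov's theorem \cite{Ta}, both operations act continuously on the space $\Psi^m$ of pseudodifferential operators of order $m$. Let $X_a=u_a\cdot\nabla$ and define
\[
G_a=-\tfrac12D^{-1/2}X_a^\sharp D^{-1/2}.
\]
This operator is real, linear in $a$, equivariant under rotations, and preserves $\HH$. The operator $\bar X_a$ is skew and commutes with every $\Pi_\ell$.

\begin{lem}\label{l:G}
There is $k_0$ such that the following holds for $a,b\in\HH^{k_0}$.
\begin{enumerate}
\item[(i)] $G_a$ is bounded on $\HH^2$, and $\|G_a\|_{\HH^r\to\HH^r}\lesssim\|u_a\|_\infty$ for $|r|\le\frac12$.
\item[(ii)] One has $\|[\Delta,G_a]-X_a+\bar X_a\|\lesssim\|a\|_{k_0}$ and
\[
\|[X_a,G_b]\|+\|[\bar X_a,G_b]\|+\|D[G_a,G_b]\|\lesssim\|a\|_{k_0}\|b\|_{k_0}.
\]
\item[(iii)] $\sum_{\ell_k=2}\|\Pi_mG_{e_k}f\|^2\gtrsim\|\Pi_{m+1}f\|^2$, uniformly in $m\ge1$ and $f\in\HH$.
\end{enumerate}
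\end{lem}

\begin{proof}
The maps $a\mapsto X_a,\bar X_a\in\Psi^1$ and $a\mapsto G_a\in\Psi^0$ are continuous on $C^\infty$. Moreover,
\[
[\Delta,G_a]=-D[D,G_a]-[D,G_a]D=\tfrac12D^{1/2}(X_a-\bar X_a)D^{-1/2}+\tfrac12D^{-1/2}(X_a-\bar X_a)D^{1/2}.
\]
A commutator of scalar pseudodifferential operators of orders $m$ and $m'$ has order $m+m'-1$. A continuous linear or bilinear map on $C^\infty$ with values in a normed space is bounded in terms of one Sobolev norm. This gives (ii) and the first part of (i).

Since $X_af=\operatorname{div}(u_af)$, interpolation gives $\|D^{-\theta}X_aD^{\theta-1}\|\lesssim\|u_a\|_\infty$ for $\theta\in[0,1]$. The operation $\sharp$ is bounded in operator norm and commutes with multiplication by powers of $D$. This gives the rest of (i).

By \eqref{e:hw} with $n=2$, the invariant form $\sum_{\ell_k=2}\|\Pi_{m+1}X_{e_k}g\|^2$ is at least $cm^2\|g\|^2$ on $E_m$. Taking traces and using that $X_a$ is skew, we get $\sum_{\ell_k=2}\|\Pi_mG_{e_k}\Pi_{m+1}\|_{\HS}^2\gtrsim m$. The form in (iii) is invariant, so (iii) follows from Schur's lemma.
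\end{proof}

\begin{lem}\label{l:gauge}
Set $G=G_{\omega(t)}$, $\hat v=e^{-G}v$ and $\kappa(t)=C(1+\|\omega\|_s)^2e^{C\|u_\omega\|_\infty}$, with $C$ large enough. Then
\begin{equation}\label{e:gauge}
d\hat v=(\Delta-\bar X_\omega+F)\hat v\,dt+\sum_kS_k\hat v\,dW^k ,
\end{equation}
where the adapted operators $F$ and $S_k$ satisfy
\[
\|F\|+\sum_k\|S_k\|^2+\sum_{\ell_k=2}\|D^{1/2}(S_k+q_kG_{e_k})\|\le\kappa(t).
\]
\end{lem}

\begin{proof}
We use repeatedly the identity
\begin{equation}\label{e:conj}
e^{-\theta G}Ze^{\theta G}=Z+\int_0^\theta e^{-\theta'G}[Z,G]e^{\theta'G}\,d\theta' .
\end{equation}
Apply it to $Z=\Delta$, and then to $Z=X_\omega$ and $Z=\bar X_\omega$. By Lemma~\ref{l:G}, the operator $e^{-G}(\Delta-X_\omega)e^G$ equals $\Delta-\bar X_\omega$ plus an operator of norm at most $\kappa/10$. The remaining part $B(\cdot,\omega)$ of $L_\omega$ has norm $O(\|\omega\|_s)$.

The process $\omega$ is a semimartingale in $\HH^{k_0}$, and $a\mapsto e^{-G_a}$ is smooth on that space. It\^o's formula gives \eqref{e:gauge} with
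\[
S_k=-q_k\int_0^1e^{-\theta G}G_{e_k}e^{\theta G}\,d\theta .
\]
The drift of $\omega$ and the It\^o correction contribute bounded terms to $F$. They are controlled by Lemma~\ref{l:G}(i), since $\sum_kq_k^2\|u_{e_k}\|_\infty^2<\infty$. The last bound follows from \eqref{e:conj} with $Z=G_{e_k}$, using (i) with $r=\frac12$ and (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{t:high}}

Let $K$ be large, $\kappa=K^{1/100}$ and $m_0=\lceil K^{1/8}\rceil$. Call an event \emph{negligible} if its probability is $O(K^{-p})$ for every $p$. We work on a time interval of length at most $K+2$, and we stop all processes when $\kappa(t)$ reaches $\kappa$. By Lemma~\ref{l:mom}, the event that this happens is negligible.

Put $f=\hat v/\|\hat v\|$ and $x_m=\|\Pi_{\le m}f\|^2$. The operator $\bar X_\omega$ does not affect $x_m$. The Laplacian contributes at least $2(\mu_{m+1}-\mu_m)x_m(1-x_m)$ to its drift. By It\^o's formula, the drift $d_m$ and the martingale part $\MM$ of $x_m$ satisfy
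\begin{equation}\label{e:x}
d_m\ge4m\,x_m(1-x_m)+\sum_k\|\Pi_{\le m}S_kf\|^2-C\kappa\sqrt{x_m},\qquad d\scal{\MM}\le C\kappa x_m\,dt .
\end{equation}
By Lemmas~\ref{l:gauge} and~\ref{l:G}(iii), the sum is at least $c(x_{m+1}-x_m)-C\kappa^2/m$. In the next two steps $m_0\le m\le K+1$, so that $\kappa^2\ll m$.

\textit{Step 1: if $x_m\ge\frac12$ at a stopping time, then $x_m\ge\frac13$ from then on, outside a negligible event.} For $x_m\in[\frac13,\frac23]$ we have $d_m\ge m/2$, and in any case $d_m\ge-C\kappa$. Let $\theta=c_1m/\kappa$ with $c_1$ small. The process $e^{-\theta(x_m-1/3)}$ has non-positive drift when $x_m\in[\frac13,\frac23]$, and drift at most $C\theta^2\kappa e^{-\theta/3}$ when $x_m\ge\frac23$. The probability that it reaches $1$ is therefore at most $e^{-\theta/6}+CK\theta^2\kappa e^{-\theta/3}$.

\textit{Step 2: if $x_{m+1}\ge\frac12$ at a stopping time, then $x_m$ reaches $[\frac12,1]$ within one unit of time, outside a negligible event.} By Step 1 we may also stop when $x_{m+1}$ reaches $\frac13$. Before that, and while $x_m\le\frac12$, \eqref{e:x} gives $d_m\ge c(mx_m+1)$. To see this, use the bound on the sum when $x_m\le\frac16$, and use $C\kappa\sqrt{x_m}\le mx_m+C^2\kappa^2/m$.

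Let $\eps=C_1\kappa/m$ with $C_1$ large. The drift of $(x_m+\eps)^{-1}$ is at most
\[
-\frac{c(mx_m+1)-C\kappa x_m/\eps}{(x_m+\eps)^2}\le-\frac{c}{2\eps}\,\frac1{x_m+\eps}.
\]
Up to the stopping time, $e^{ct/(2\eps)}(x_m+\eps)^{-1}$ is thus a supermartingale, and it starts below $1/\eps$. The probability of surviving for one unit of time is at most $\eps^{-1}e^{-c/(2\eps)}$.

\textit{Step 3: conclusion.} Let $t>K+2$ and suppose that $\Lambda(t-K-2)\le K$. At that time, Lemma~\ref{l:G}(i) gives $\|f\|_{1/2}^2\le\kappa K^{1/2}$, so that $x_{\lceil K\rceil}\ge\frac12$. We apply Step 2 at most $K$ times and then Step 1. Outside a negligible event, $x_{m_0}\ge\frac13$ at time $t-\tau$, where $\tau=K^{-1/3}$. Using Lemma~\ref{l:G}(i) again,
\[
\|v(t-\tau)\|_{-1/2}\gtrsim\kappa^{-1}m_0^{-1/2}\|v(t-\tau)\| .
\]
On the other hand, $\|\partial_tv\|_{-2}\lesssim\kappa\|v\|$, so interpolation gives
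\[
\|v(t)-v(t-\tau)\|_{-1/2}\lesssim(\tau\kappa)^{1/4}\|v(t-\tau)\| .
\]
Since $(\tau\kappa)^{1/4}\ll\kappa^{-1}m_0^{-1/2}$, we obtain $\|v(t)\|\ge K^{-1}\|v(t-\tau)\|$. By \eqref{e:convex}, $\Lambda(t)\lesssim K^{1/3}\log K$.

If $\tau\le t\le K+2$, the same conclusion follows from Step 1 alone, because $x_{m_0}(0)\ge\frac12$. If $t\le\tau$, then $\Lambda(t)\le2\Lambda(0)$ outside a negligible event. Altogether,
\[
\Prob\bigl(\Lambda(t)>K^{1/2}\bigr)\le C_pK^{-p}+\mathbf 1_{t>K+2}\,\Prob\bigl(\Lambda(t-K-2)>K\bigr).
\]
We iterate this with $K^2,K^4,\dots$ in place of $K$. The iteration ends after finitely many steps and gives $\Prob(\Lambda(t)>K^{1/2})\lesssim_pK^{-p}$. \qed

\subsection{A deterministic consequence}

The following by-product is not used later. A finite-dimensional reduction on the sphere was proposed in \cite{TW} using Kwak's transform; see \cite{KZ2} for the problem with that approach.

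\begin{prop}
Let $h$ be smooth with mean zero. There is $m$ such that the global attractor of $\partial_t\omega=\Delta\omega-B(\omega,\omega)+h$ is contained in the graph of a Lipschitz function on $\Pi_{\le m}\HH$.
\end{prop}

\begin{proof}
Let $\omega_1,\omega_2$ be complete trajectories in the attractor, which is bounded in every $\HH^r$. Their difference solves $\partial_tv=\Delta v-L_av$ with $a=(\omega_1+\omega_2)/2$. As in Lemma~\ref{l:gauge}, $\hat v=e^{-G_a}v$ solves $\partial_t\hat v=(\Delta-\bar X_a+F)\hat v$ with $F$ uniformly bounded. For $n$ large, $V=\|\Pi_{>n}\hat v\|^2-\|\Pi_{\le n}\hat v\|^2$ satisfies $V'\le-(\mu_n+\mu_{n+1})V$. Since $V$ is bounded as $t\to-\infty$, we have $V\le0$. By Lemma~\ref{l:G}(i) with $r=0$ and $r=-\frac12$,
\[
\|v\|\lesssim\|\Pi_{\le n}e^{-G_a}v\|\lesssim\|\Pi_{\le m}v\|+(n/m)^{1/2}\|v\| .
\]
For $m\gg n$ the last term can be absorbed. The inverse of $\Pi_{\le m}$ on the attractor is then Lipschitz, and it extends to all of $\Pi_{\le m}\HH$.
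\end{proof}

\section{A bracket estimate for tangent vectors}\label{s:bracket}

In this section $\sigma$ is fixed with $q_k\asymp\ell_k^{-\alpha}$ for all $k$, and $A$ is large. Implicit constants do not depend on $A$. From now on $J$ is restricted to $\HH'$ and $J^*$ is its adjoint there. The solution $v$ of \eqref{e:v} starts from an arbitrary non-zero $\GG_0$-measurable element of $\HH'\cap\HH^1$. Let $\FF^+_t$ be generated by the path of $\xi$, by $w(t)$, and by the increments of $W$ after time $t$. These $\sigma$-algebras decrease in $t$.

\subsection{One bracket}

The next lemma plays the role that Norris's lemma has in \cite{GH}.

\begin{lem}\label{l:one}
Let $K\ge A$ and $\tau=K^{-8}$, and let $h\in\HH$ be deterministic with $\|h\|_s\le K$. Let $g$ be $\GG_t$-measurable and $p$ be $\FF^+_{t+\tau}$-measurable, both with values in $\HH'$, with $\|g\|\le K$ and $\|p\|_5\le K$. Then
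\[
\Prob\bigl(|\scal{p,L_hg}|\ge K^{-1},\ |\scal{p,J_{t,t+\tau}g}|\le K^{-21}\bigr)\lesssim K^{-1}.
\]
\end{lem}

\begin{proof}
Take $t=0$. We perturb $w$ on $[0,\tau]$ without changing its endpoints. Let $\chi(t)=6t(\tau-t)/\tau^2$, so that $\int_0^\tau\chi=\tau$. Let $\tau^*$ be the first time at which $\|w\|_s+|\xi|\ge K$. Then $\Prob(\tau^*\le\tau)\lesssim K^{-1}$. For $0<z\le K^{-10}$, solve
\[
\partial_t\rho=\Delta\rho-A\xi\RR\rho-L_w\rho-\chi B(\rho,\rho),\qquad\rho(0)=zh,
\]
up to time $\tau\wedge\tau^*$. The $\HH^s$ energy estimate and \eqref{e:bil} give
\[
\sup\|\rho\|_s^2+\int\|\rho\|_{s+1}^2\,dt\lesssim z^2K^2 .
\]
Let $W^z$ be $W$ shifted by the integral of the adapted control $\sigma^{-1}\chi'\rho\,\mathbf 1_{t<\tau\wedge\tau^*}$. Since $s+1=\alpha$, this control has $L^2$ norm $O(zK/\tau)=O(K^{-1})$. By Girsanov's theorem and Pinsker's inequality, conditionally on $\GG_0$, the laws of $W^z$ and $W$ are at total variation distance $O(K^{-1})$.

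On $\{\tau^*>\tau\}$, the solution driven by $W^z$ is $w+\chi\rho$. It agrees with $w$ at time $\tau$, so $g$ and $p$ are unchanged. Let $J^z$ be its Jacobian and set $\phi(z)=\scal{p,J^z_{0,\tau}g}$. By Duhamel's formula,
\[
\phi(z)-\phi(0)=-\int_0^\tau\chi(t)\scal{J^*_{t,\tau}p,\ L_{\rho(t)}J^z_{0,t}g}\,dt .
\]
Energy estimates bound $\|J^*_{t,\tau}p\|_5$, $\|\rho/z\|_s$ and $\|J^z_{0,t}g\|$ by $CK$. Since $|A\xi|\le K^2$, the equations then give
\[
\|J^*_{t,\tau}p-p\|_3+\|\rho/z-h\|_{s-2}+\|J^z_{0,t}g-g\|_{-2}\lesssim\tau K^3 .
\]
By \eqref{e:bil}, $|\scal{p,L_ab}|\lesssim\|p\|_3\|a\|_6\|b\|_{-2}$. Therefore
\[
\phi(z)-\phi(0)=-z\tau\bigl(\scal{p,L_hg}+O(K^{-3})\bigr).
\]

Take $z_j=jK^{-11}$ for $1\le j\le K$. If $|\scal{p,L_hg}|\ge K^{-1}$, the numbers $\phi(z_j)$ are at least $K^{-20}/2$ apart. So, on $\{\tau^*>\tau\}$, the event in the lemma occurs for at most one of the noises $W^{z_j}$. If $\pi$ is its probability, summing over $j$ gives $\lfloor K\rfloor(\pi-CK^{-1})\le1+K\,\Prob(\tau^*\le\tau)$.
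\end{proof}

\subsection{The bracket condition}

For constants $r_0$ and $\eps_0$ given by the next lemma, define the cone
\[
\CC=\{p\in\HH'\setminus\{0\}:\|\Pi_{>27}p\|_{r_0}\le\eps_0\|p\|\}.
\]

\begin{lem}\label{l:alg}
There are absolute constants $d$, $r_0=d+6$ and $\eps_0\in(0,\frac12)$ with the following property. Let $p\in\CC$ and $g\in\HH'$ be unit vectors with $\|g\|_1\le K$. Then there are $Z_1,\dots,Z_d\in\{1,\RR_1,\RR_2,\RR_3\}$ and $k$ with $\ell_k\lesssim K$ such that
\[
|\scal{Z_1\cdots Z_dp,\ L_{e_k}g}|\gtrsim K^{-3}.
\]
\end{lem}

\begin{proof}
We have $\scal{p,L_hg}=\scal{L_g^*p,h}$. By \eqref{e:adj}, $\Delta L_g^*p$ is the commutator of $\{\cdot,p\}$ with $\Delta$, applied to $\Delta^{-1}g$. Hence
\begin{equation}\label{e:comm}
\|L_g^*p\|_{r+2}\lesssim\|p\|_{r+5}\|g\|_r,\qquad r=0,1 .
\end{equation}
For $g=\zeta^\ell$ and $p=\zeta^{n-1}x_3$, \eqref{e:hw} gives
\[
\Delta L_g^*p=i\ell\Bigl(1-\frac{\mu_{\ell+n-1}}{\mu_\ell}\Bigr)\zeta^{\ell+n-1}.
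\]
The coefficient has modulus at least $2$ when $n\ge2$. By Schur's lemma,
\begin{equation}\label{e:ell}
\sum_{\ell_i=n}\|L_g^*e_i\|_2^2\gtrsim\|g\|^2,\qquad2\le n\le27 .
\end{equation}

On $E_\ell$ with $\ell\ge2$, the $\RR_i$ are a common non-zero multiple of the $\partial_i$, so they act absolutely irreducibly. The $E_\ell$ have different dimensions. By the density theorem for semisimple modules, there is $d$ such that the products $Z_1\cdots Z_d$ span $\bigoplus_{\ell=2}^{27}\operatorname{End}(E_\ell)$.

Choose $n\le27$ with $\|\Pi_np\|\gtrsim1$. For each $e_i\in E_n$ there is a linear combination $Z^{(i)}$ of such products, with bounded coefficients, such that $Z^{(i)}\Pi_{\le27}p=e_i$. Then $\|Z^{(i)}p-e_i\|_6\lesssim\eps_0$. If $\eps_0$ is small, \eqref{e:comm} and \eqref{e:ell} show that $\|L_g^*Zp\|_2\gtrsim1$ for one of the products $Z$. We also have $\|L_g^*Zp\|_3\lesssim K$. A fixed fraction of the $\HH^2$ norm is therefore carried by the $O(K^2)$ modes of degree $O(K)$, and one of them has a coefficient of size at least $cK^{-3}$.
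\end{proof}

\begin{prop}\label{p:reg}
There is $C_*$ such that, for every $K\ge A$, there is $t_K\in(0,K^{-1})$ with the following property. If $t\ge t_K$ and $p$ is $\FF_t^+$-measurable, then
\[
\Prob\bigl(p\in\CC,\ \Lambda(t-t_K)\le K^2,\ |\scal{p,v(t)}|\le K^{-C_*}\|p\|\,\|v(t)\|\bigr)\lesssim K^{-1}.
\]
\end{prop}

\begin{proof}
Set $K_1=K^{s+4}$, $K_{j+1}=K_j^{21}$ and $t_K=\sum_{j=1}^{d+1}K_j^{-8}$. Let $t_0=t-t_K$ and $t_j=t_{j-1}+K_j^{-8}$. Normalise so that $\|p\|=\|v(t_0)\|=1$. Outside an event of probability $O(K^{-1})$, we have $\|w\|_s+|\xi|\le K$ and $\|v\|\le2$ on $[t_0,t]$. When applying Lemma~\ref{l:one}, we replace by zero any vector that violates its bounds.

Fix $Z_1,\dots,Z_d$ and $k$ as in Lemma~\ref{l:alg}. Put $p_j=Z_j\cdots Z_dp$ and $p_{d+1}=p$, and suppose that $|\scal{p_1,L_{e_k}v(t_0)}|\ge K_1^{-1}$. We claim that
\[
|\scal{p_j,v(t_j)}|\ge K_{j+1}^{-1},\qquad j=1,\dots,d+1,
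\]
outside an event of probability $O(K_1^{-1})$. For $j=1$ this is Lemma~\ref{l:one} with $h=e_k$. Suppose that it holds for $j$. If $Z_j=\RR_i$, then $\scal{p_j,v(t_j)}=-\scal{p_{j+1},L_{2x_i}v(t_j)}$, and we apply Lemma~\ref{l:one} with $h=2x_i$ and $K_{j+1}$. If $Z_j=1$, we use $\|v(t_{j+1})-v(t_j)\|_{-2}\lesssim K_{j+1}^{-8}K^2$ instead.

There are $O(K^2)$ choices of $Z_1,\dots,Z_d$ and $k$. By Lemma~\ref{l:alg}, one of them satisfies the initial inequality. A union bound completes the proof.
\end{proof}

\subsection{A frequency bound for large $A$}

Theorem~\ref{t:high} gives no useful control as $A\to\infty$. When all modes are forced, the following holds.

\begin{prop}\label{p:freq}
For $\theta\in(0,\frac18)$ and $A\ge A_0(\theta)$, one has $\sup_{t\ge1}\|\Lambda(t)\|_{L^2(\Prob)}\lesssim_\theta A^{2\theta}$, uniformly in $v(0)$.
\end{prop}

\begin{proof}
Let $K\ge A$ and $\tau=K^{-\theta}$. Fix a unit vector $e\in E_2$ and set $p=J^*_{t-\tau,t}e$. With probability $1-O(K^{-1})$ we have $\|w\|_s\le K^{\theta/4}$ on $[t-\tau,t]$. On this event, by \eqref{e:bil} and Duhamel's formula, $p$ is within $o(1)$ in $\HH^{r_0}$ of a unit vector of $E_2$. In particular $p\in\CC$.

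Since $\scal{e,v(t)}=\scal{p,v(t-\tau)}$, Proposition~\ref{p:reg} and \eqref{e:convex} give
\[
\Prob\bigl(\Lambda(t)>K^{2\theta}\bigr)\le CK^{-1}+\Prob\bigl(\Lambda(t-\tau-t_K)>K^2\bigr).
\]
We iterate this with $K^{1/\theta},K^{1/\theta^2},\dots$ in place of $K$. The time steps add up to less than $1$. The last term tends to $0$ because $\sup_{[0,t]}\Lambda<\infty$ almost surely. Thus $\Prob(\Lambda(t)>x)\lesssim x^{-1/(2\theta)}$ for $x\ge A^{2\theta}$.
\end{proof}

\section{An isolated resonant triad}\label{s:triad}

\subsection{Resonances}

The complex harmonics satisfy $\RR Y_{\ell,m}=im(1-2/\mu_\ell)Y_{\ell,m}$. Set $B^\theta(a,b)=e^{\theta\RR}B(e^{-\theta\RR}a,e^{-\theta\RR}b)$ and define $L^\theta$ accordingly. The coefficient with which $L^\theta$ sends the modes $(\ell_1,m_1)$ and $(\ell_2,m_2)$ to the mode $(\ell,m)$ is
\begin{equation}\label{e:coef}
e^{i\varpi\theta}\Bigl(\frac1{\mu_{\ell_2}}-\frac1{\mu_{\ell_1}}\Bigr)\int\{Y_{\ell_1,m_1},Y_{\ell_2,m_2}\}\bar Y_{\ell,m},\qquad
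\varpi=2\Bigl(\frac{m_1}{\mu_{\ell_1}}+\frac{m_2}{\mu_{\ell_2}}-\frac m{\mu_\ell}\Bigr).
\end{equation}
The integral is totally antisymmetric in the three functions. It is the product of a Clebsch--Gordan coefficient, which vanishes unless $m=m_1+m_2$, and a factor depending only on the degrees. That factor is non-zero exactly when
\begin{equation}\label{e:sel}
\ell_1+\ell_2+\ell\ \text{is odd},\qquad|\ell_1-\ell_2|<\ell<\ell_1+\ell_2 ;
\end{equation}
see \cite{Si,AS}. Let $\bar B$ and $\bar L$ be obtained by keeping only the terms with $\varpi=0$. They are the long-time averages of $B^\theta$ and $L^\theta$, so they satisfy \eqref{e:bil}.

The modes $(12,4)$, $(14,5)$ and $(13,9)$ are resonant, since $\frac4{156}+\frac5{210}=\frac9{182}$. In Racah's formula, their Clebsch--Gordan coefficient is a non-zero multiple of
\[
1-\tfrac{27}2+42-\tfrac{182}5+\tfrac{819}{110}=\tfrac6{11},
\]
so they do interact. It is observed in \cite{KL} that this triad is isolated among modes of degree at most $21$. We need this without a restriction on the degree.

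\begin{lem}\label{l:iso}
Let $(\ell,m)$ be one of these three modes. Suppose that $m_1+m_2=m$, $|m_i|\le\ell_i$, $\varpi=0$, and that \eqref{e:sel} holds. Then one of the following is true:
\begin{itemize}
\item $\ell_1=\ell_2=\ell$;
\item one of the modes $(\ell_i,m_i)$ equals $(\ell,m)$ and the other has order $0$;
\item the $(\ell_i,|m_i|)$ are the two other modes of the triad.
\end{itemize}
\end{lem}

\begin{proof}
If two of the three degrees coincide, then $\varpi=0$ gives one of the first two cases. Suppose that the degrees are distinct, and let $r=m/\mu_\ell$. Write $\{\ell_1,\ell_2\}=\{j,j'\}$. The order $m_*$ of the mode of degree $j$ is
\begin{equation}\label{e:m}
m_*=r\mu_j\,\frac{\mu_{j'}-\mu_\ell}{\mu_{j'}-\mu_j}=r\mu_j+\frac{r\mu_j(\mu_j-\mu_\ell)}{\mu_{j'}-\mu_j}.
\end{equation}
If $\ell<j<j'$, then $j'\le j+\ell-1$, and $m_*\le j$ gives $r(j^2-1)(j+2\ell)\le(\ell-1)(2j+\ell)$. Hence $\min(\ell_1,\ell_2)$ is at most $23$, $16$, $25$ for $\ell=12$, $13$, $14$ respectively.

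In these three cases $r=\frac1{39},\frac9{182},\frac1{42}$. Since $r\mu_{\ell_1}\mu_{\ell_2}$ is an integer, we can choose $j$ so that $\mu_j$ is divisible by $13$, $13$, $7$ respectively. Let $N$ be the numerator of $r\mu_j$ in lowest terms, multiplied by $|\mu_j-\mu_\ell|$. By \eqref{e:m}, $\mu_{j'}-\mu_j$ divides $N$. The table lists all remaining cases. In each row $j'$ increases in steps of $2$, and $j'=j$ and $j'=\ell$ are omitted.
\begin{center}
\begin{tabular}{ccrcl}
$\ell$&$j$&$N$&range of $j'$&$(j',m_*)$ with $\mu_{j'}-\mu_j$ dividing $N$\\\hline
12&13&364&2--24&$(14,9)$\\
12&25&24700&14--22&none\\
12&26&9828&15--23&none\\\hline
13&12&1404&2--24&$(14,4)$\\
13&25&105300&15&none\\
13&26&126360&14--16&none\\\hline
14&6&168&9--19&none\\
14&7&616&8--20&none\\
14&13&364&2--26&$(12,9)$\\
14&20&2100&7--33&$(21,60)$\\
14&21&2772&8--34&$(20,-55)$, $(22,74)$\\
14&27&9828&16--24&$(24,-45)$\\
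14&28&34916&15--25&none\\
14&34&83300&21--25&none\\
14&35&31500&22--24&none
\end{tabular}
\end{center}
The only entries with $|m_*|\le j$ are those of the triad.
\end{proof}

Let $\TT\simeq\mathbb C^3$ be the six-dimensional real space spanned by the three modes and their conjugates, and let $P$ be the orthogonal projection onto it. Set
\[
V=\TT\oplus\operatorname{span}\{Y_{\ell,0}:2\le\ell\le27\},
\]
and let $V^\perp$ be its complement in $\HH'$. By \eqref{e:coef}, two inputs of equal degree do not interact. In particular $\bar L_a$ produces no mode of order $0$: the inputs would have opposite orders, and $\varpi=0$ would force equal degrees or two inputs of order $0$. For $a=z+y$ with $z=Pa$, Lemma~\ref{l:iso} therefore gives
\begin{equation}\label{e:struct}
\begin{gathered}
\bar L_a\TT\subset\TT,\qquad\bar L_z\HH'\subset\TT,\qquad\bar L_aV^\perp\subset V^\perp,\\
-P\bar B(a,a)=b(z)+\Phi_yz,\qquad-\bar L_a|_\TT=Db(z)+\Phi_y .
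\end{gathered}
\end{equation}
Here $\Phi_y$ comes from the modes of order $0$. It multiplies each coordinate by an imaginary number of size $O(\|y\|)$. Ordering the coordinates by the degrees $12,14,13$, we have
\[
b(z)=i\gamma\bigl(c_1\bar z_2z_3,\ c_2\bar z_1z_3,\ c_3z_1z_2\bigr),
\]
where $\gamma\in\R\setminus\{0\}$, $c_1=\frac1{182}-\frac1{210}$, $c_2=\frac1{156}-\frac1{182}$ and $c_3=c_1+c_2$. This field is divergence-free and $\scal{b(z),z}=0$.

\subsection{Chaos in the triad}

For a standard Brownian motion $\hat W$ in $\TT$, consider
\begin{equation}\label{e:triad}
dz=(\Delta z+b(z))\,dt+R\,d\hat W,
\end{equation}
and let $\hat J_t$ be its Jacobian.

We use the following result, \cite[Thm~C]{BBPS}. Consider $dx=(b(x)+\eps\mathsf Ax)\,dt+\sqrt\eps\sum_kX_k\,dW^k$ in $\R^n$. Assume that $b\ne0$ is quadratic and divergence-free with $x\cdot b(x)=0$, that $\mathsf A$ is symmetric and negative definite, and that the $X_k$ are constant. Assume also that the lifts of these vector fields to $\R^n\times\mathbb S^{n-1}$ satisfy the parabolic H\"ormander condition uniformly in $\eps\in(0,1)$, and that the lifted process has a unique stationary density for each $\eps$. Then the top exponent satisfies $\lambda^\eps/\eps\to\infty$ as $\eps\to0$.

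\begin{lem}\label{l:triad}
For every $\lambda>0$ there is $R\ge1$ such that, for all sufficiently large $T$, all initial conditions $z(0)$ and all unit vectors $f\in\TT$,
\[
\E\log|\hat J_Tf|\ge4\lambda T-|z(0)|^2 .
\]
\end{lem}

\begin{proof}
Rescaling $z$ and time by $R$ puts \eqref{e:triad} in the above form with $\eps=1/R$. The exponent of \eqref{e:triad} is then $\lambda^\eps/\eps$.

The noise spans $\TT$. Bracketing it with the drift gives, in the spherical variable, the vector fields induced by the constant matrices $Db(e)$, $e\in\TT$. These do not depend on $\eps$. Divide the $j$th coordinate by $\sqrt{c_j}$. The matrices $Db(e_1,0,0)$ and $Db(0,e_2,0)$ then become all the off-diagonal skew-Hermitian matrices in the positions $(2,3)$ and $(1,3)$. They generate $\mathfrak{su}(3)$, which acts transitively on the sphere. This proves the uniform bracket condition.

It also proves approximate controllability. Indeed, the path of $z$ can be prescribed freely, and holding $z$ at $e/\tau$ for a short time $\tau$ approximates $\exp Db(e)$. Since $|z|^2$ is a Lyapunov function, the lifted process has a unique stationary measure, and this measure has a density. We can therefore fix $R$ so that the exponent of \eqref{e:triad} exceeds $4\lambda$.

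Now $\log|\hat J_Tf|$ is the time integral, along the lifted process, of a continuous function bounded by $C(1+|z|)$. Moreover $\E\int_0^T|z|^2\le|z(0)|^2/2+CT$. Hence
\begin{equation}\label{e:crude}
\log|\hat J_Tf|\ge-C\int_0^T(1+|z|)\,dt,\qquad C\,\E\int_0^T(1+|z|)\,dt\le C'T+\tfrac12|z(0)|^2 .
\end{equation}
Suppose that the lemma fails along $T_n\to\infty$, with data $z_n$ and $f_n$. By \eqref{e:crude}, $|z_n|^2\lesssim T_n$. The expected occupation measures on $[0,T_n]$ then have bounded second moments, so they converge to the stationary measure. By the Furstenberg--Khasminskii formula, $T_n^{-1}\E\log|\hat J_{T_n}f_n|$ converges to the exponent. This is a contradiction.
\end{proof}

\section{Averaging}\label{s:avg}

Fix $\lambda>0$ and take $R$ from Lemma~\ref{l:triad}. From now on $\sigma$ satisfies
\begin{equation}\label{e:sigma}
q_k=R\ \text{ if }e_k\in\TT,\qquad q_k\asymp\ell_k^{-\alpha},\qquad\|(1-P)\sigma\|_{\HS}\le\delta\le1 .
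\end{equation}
We will choose $T\ge1$ in terms of $\lambda$ and $R$, then $\delta$, then $\sigma$, and finally let $A\to\infty$. We write $y=(1-P)w$.

An event holds \emph{with high probability} if its complement has probability $O(A^{-c})$ for some $c>0$. A random variable is \emph{tame} if some positive moment of it is bounded uniformly in $A$. Sums and products of tame variables are tame. For each $\eps>0$, a tame variable is at most $A^\eps$ with high probability.

\subsection{One block of time}

Let $\tilde J_{0,t}=e^{\Theta(t)\RR}J_{0,t}$, which is the propagator of $\Delta-L^{\Theta(t)}_{\tilde w}$. Let $\bar J$ be the propagator of $\Delta-\bar L_{\tilde w}$. Put
\[
\YY=\int_0^T\|y\|_1^2\,dt,\qquad\ZZ=\int_0^T\|w\|_1^2\,dt .
\]
By \eqref{e:bil}, both propagators and their adjoints have norm at most $e^{C\ZZ}$, which is tame. Smoothing on a time interval of length $c(1+\sup\|w\|_s^2)^{-1}$ shows that $\|J^*_{0,T}\|_{\HH\to\HH^{r_0+1}}$ is tame as well.

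By \eqref{e:struct}, the component in $\TT^\perp$ of a solution of the averaged equation solves a closed equation that involves only $y$. Since $\mu_2=6$, \eqref{e:bil} gives
\begin{equation}\label{e:contract}
(1-P)\bar J_{0,T}P=0,\qquad\bar J_{0,T}V^\perp\subset V^\perp,\qquad\|(1-P)\bar J_{0,T}\|\le e^{-3T+C_1\YY},
\end{equation}
where $C_1$ is an absolute constant.

The process $\hat W=\int e^{\Theta\RR}P\,dW$ is a standard $\GG_t$-Brownian motion in $\TT$. Set $\tilde z=P\tilde w$ and $\tilde y=\tilde w-\tilde z$, and define $\varrho$, with $\varrho(0)=0$, by
\begin{equation}\label{e:ztilde}
d\tilde z=\bigl(\Delta\tilde z+b(\tilde z)+\Phi_{\tilde y}\tilde z\bigr)dt+R\,d\hat W+d\varrho .
\end{equation}

\begin{lem}\label{l:avg}
There is $c_0>0$ such that, with high probability,
\begin{equation}\label{e:block}
\|\tilde J_{0,T}-\bar J_{0,T}\|+\sup_{t\le T}|\varrho(t)|+\sup_{t\le T}\Bigl|\int_0^t\scal{B(w,w),Pw}\Bigr|\le A^{-c_0}.
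\end{equation}
\end{lem}

\begin{proof}
The variable $\Theta(t)-\Theta(t')$ is Gaussian with variance at least $cA^2|t-t'|^2$. Hence $\E|\int_Ie^{i\varpi\Theta}|^2\lesssim(|\varpi|A)^{-1}$ for every interval $I\subset[0,T]$. Let $\Xi(\varpi)$ be the supremum of $|\int_0^te^{i\varpi\Theta}\phi|$ over $t\le T$ and $\|\phi\|_{C^{1/3}}\le1$. Freezing $\phi$ on $n$ equal intervals and optimising over $n$ gives
\[
\|\Xi(\varpi)\|_{L^2(\Prob)}\lesssim\inf_n\bigl(n^{-1/3}+n(|\varpi|A)^{-1/2}\bigr)\lesssim(|\varpi|A)^{-1/8}
\]
when $|\varpi|A\ge1$. The final bound is trivial otherwise.

Let $K=A^{1/200}$. For a path $f$, set
\[
[f]=\sup\|f\|+\|f\|_{L^2\HH^1}+K^{-2}\|\Pi_{\le K}f\|_{C^{1/3}} .
\]
We claim that there is a tame variable $\mathcal X$ such that, for all paths $f$ and $g$,
\begin{equation}\label{e:osc}
\sup_{t\le T}\Bigl|\int_0^t\scal{(L^\Theta_{\tilde w}-\bar L_{\tilde w})f,g}\Bigr|\le K^{-1}\mathcal X\,[f]\,[g].
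\end{equation}
By \eqref{e:bil}, replacing $\tilde w$, $f$, $g$ by their projections under $\Pi_{\le K}$ produces an error $O(K^{-1}\sup\|w\|_s[f][g])$. What remains is a sum of $O(K^6)$ terms. Each has a coefficient $O(K)$ and a frequency with $|\varpi|\gtrsim K^{-6}$. The sum is at most $K^{12}A^{-1/8}[f][g]$ times a tame variable, and $K^{12}A^{-1/8}\le K^{-1}$. This proves \eqref{e:osc}.

Taking $f=\tilde w$ and constant $g\in\TT$ bounds $\varrho$, by \eqref{e:struct}. Taking $f=\tilde w$ and $g=\tilde z$ bounds the last term of \eqref{e:block}, since $\scal{\bar B(\tilde w,\tilde w),\tilde z}=0$. For the first term, use Duhamel's formula and take $f=\tilde J_{0,t}f_0$ and $g=\bar J^*_{t,T}g_0$ with unit vectors $f_0,g_0$. The energy estimate and the equations bound $[f]$ and $[g]$ by a tame variable that does not depend on $f_0$ or $g_0$.
\end{proof}

We now compare the growth in $\TT$ with that of the triad. Let $\hat J$ be the Jacobian of \eqref{e:triad}, started at $Pw(0)$ and driven by $\hat W$.

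\begin{lem}\label{l:compare}
Let $T$ be as in Lemma~\ref{l:triad}. There are $N_-$, $N_+$ and $\Gamma$, depending only on $\lambda$, $R$ and $T$, with the following property. For a $\GG_0$-measurable unit vector $f\in\TT$, set $g=\log|\bar J_{0,T}f|$, and let $\hat g$ be $\log|\hat J_Tf|$ truncated to $[-N_-,N_+]$. Then
\[
\E[\hat g\mid\GG_0]\ge4\lambda T-1-2\|w(0)\|^2 .
\]
Moreover, if $A$ is large and \eqref{e:block} holds, then $g\ge\hat g-1-\Gamma\YY-\ZZ/T$.
\end{lem}

\begin{proof}
Truncation from below only increases the expectation. For large $|Pw(0)|$, the first bound follows from \eqref{e:crude}, whatever $N_+\ge0$ is. For bounded $|Pw(0)|$, it follows from Lemma~\ref{l:triad} and uniform integrability, once $N_+$ is large.

Since $\Phi$ is skew, $g\ge-C(T+\sqrt{T\ZZ})$. Choose $\ZZ_0$ so that this is at least $N_+-\ZZ/T$ whenever $\ZZ\ge\ZZ_0$, and set $N_-=C(T+\sqrt{T\ZZ_0})$. It remains to consider $\ZZ\le\ZZ_0$, in which case $g\ge-N_-$.

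Subtract \eqref{e:ztilde} from \eqref{e:triad}. We have $\int|\tilde z|^2\le\ZZ_0$ and $\int|\Phi_{\tilde y}|^2\lesssim\YY$. Gronwall's lemma and a continuity argument give $\sup|z-\tilde z|\le C(\ZZ_0)(\sqrt\YY+A^{-c_0})$, provided that the right-hand side is small. Comparing the two linearised equations, we find $\eps_1>0$ such that $|g-\log|\hat J_Tf||\le1$ whenever $\YY\le\eps_1$ and $A$ is large. In that case $g\ge\hat g-1$. If $\YY>\eps_1$, the claim holds with $\Gamma=(N_++N_-)/\eps_1$.
\end{proof}

\subsection{Many blocks}

Let $n_A=\lceil\log^2A\rceil$. An index $j$ indicates that a quantity refers to the block $[jT,(j+1)T]$, with $\Theta$ restarted at $jT$. The operators $e^{\theta\RR}$ are unitary and preserve $\TT$ and $V$, so the change of frame between blocks affects none of our estimates. With high probability, \eqref{e:block} holds on all blocks $j<n_A$.

\begin{lem}\label{l:sums}
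There is $C_0$, depending only on $R$, such that for every $\eps>0$ the following holds with high probability. For all $0\le k<n\le n_A$, with sums taken over $k\le j<n$,
\begin{gather*}
\sum\|w(jT)\|^2\le C_0(n-k)+\eps\log A,\qquad\sum\ZZ_j\le C_0T(n-k)+\eps\log A,\\
\sum\YY_j\le\delta^2T(n-k)+\eps\log A .
\end{gather*}
\end{lem}

\begin{proof}
It suffices to treat a fixed pair $k,n$. Iterating Lemma~\ref{l:mom}(i) gives $\E\exp(\eta\sum\|w(jT)\|^2)\le C^{n-k}$, and the first bound follows.

For the third bound, use $\scal{B(w,w),w}=0$ to write
\[
d\|y\|^2+2\|y\|_1^2\,dt=\bigl(2\scal{B(w,w),Pw}+\|(1-P)\sigma\|_{\HS}^2\bigr)dt+d\MM,\qquad d\scal\MM\le4\|y\|_1^2\,dt .
\]
With high probability, $\|y(kT)\|^2\le\frac\eps3\log A$, and the increment of $\MM-\frac14\scal\MM$ is at most $\frac\eps3\log A$ by the exponential martingale inequality. By \eqref{e:block}, the nonlinear term contributes at most $2n_AA^{-c_0}$. This gives the third bound. The second follows from \eqref{e:ens} in the same way.
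\end{proof}

We now fix $T$ as in Lemma~\ref{l:triad} with $\lambda T\ge4+3C_0$. Then we fix $\delta$ with $\Gamma\delta^2\le\lambda$ and $C_1\delta^2\le3$, and any $\sigma$ satisfying \eqref{e:sigma}.

\begin{prop}\label{p:grow}
With high probability, there are a basis vector $e_i\in\TT$ and an integer $0\le k<n_A$ such that $p=J^*_{kT,n_AT}e_i$ belongs to $\CC$ and $\|p\|\ge e^{\lambda Tn_A}$.
\end{prop}

\begin{proof}
Fix a unit vector $e\in\TT$ and let $v_j=J_{0,jT}e$. Apply Lemma~\ref{l:compare} on block $j$ with $f=Pv_j/|Pv_j|$, or with $f=e$ if $Pv_j=0$. The $\hat g_j$ are bounded. By Azuma's inequality, with high probability and for all $k<n\le n_A$,
\[
\sum_{k\le j<n}\bigl(\hat g_j-\E[\hat g_j\mid\GG_{jT}]\bigr)\ge-(n-k)-\eps\log A .
\]
Combine this with Lemmas~\ref{l:compare} and~\ref{l:sums}, taking $\eps$ small. With high probability, for all $k<n\le n_A$, we obtain
\begin{equation}\label{e:windows}
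\prod_{k\le j<n}e^{g_j-1}\ge A^{-c_0/8}e^{2\lambda T(n-k)},\qquad
\prod_{k\le j<n}e^{-3T+C_1\YY_j}\le A^{c_0/8}.
\end{equation}
We may also assume that each averaged propagator has norm at most $A^{c_0/8}$.

\textit{Forward estimate.} Let $a_j=|Pv_j|$ and $b_j=\|(1-P)v_j\|$. We show by induction that $b_n\le A^{-c_0/2}a_n$. Assume this for all $j<n$. By \eqref{e:block}, and since $e^{g_j}\ge A^{-c_0/8}$,
\[
a_{j+1}\ge e^{g_j}a_j-A^{c_0/8}b_j-2A^{-c_0}a_j\ge e^{g_j-1}a_j,\qquad j<n .
\]
In particular $a_j\le A^{c_0/8}a_n$. By \eqref{e:contract} and \eqref{e:block}, $b_{j+1}\le e^{-3T+C_1\YY_j}b_j+2A^{-c_0}a_j$. Since $b_0=0$, \eqref{e:windows} gives $b_n\le2n_AA^{-3c_0/4}a_n$, which closes the induction.

It follows that $a_{n_A}\ge3e^{\lambda Tn_A}$ for large $A$. Hence $\|J^*_{0,n_AT}e_i\|\ge e^{\lambda Tn_A}$ for one of the six basis vectors $e_i$ of $\TT$.

\textit{Backward estimate.} Put $p_j=J^*_{jT,n_AT}e_i$ and choose $k$ to maximise $\|p_k\|$. Then $\|p_k\|\ge e^{\lambda Tn_A}$, so $k<n_A$. Let $Q$ be the orthogonal projection onto $V^\perp$. Taking adjoints in \eqref{e:contract}, we get
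\[
\|Qp_j\|\le e^{-3T+C_1\YY_j}\|Qp_{j+1}\|+A^{-c_0}\|p_{j+1}\| .
\]
Since $Qp_{n_A}=0$, this gives $\|\Pi_{>27}p_k\|\le\|Qp_k\|\le n_AA^{-7c_0/8}\|p_k\|$. For any $\eps>0$, we also have $\|p_k\|_{r_0+1}\le A^\eps\|p_{k+1}\|\le A^\eps\|p_k\|$ with high probability. Interpolating between these two bounds shows that $p_k\in\CC$.
\end{proof}

\section{Positivity of the Lyapunov exponent}\label{s:main}

We keep $\lambda$, $T$ and $\sigma$ as in Section~\ref{s:avg}.

\subsection{Noise on all modes}

\begin{prop}\label{p:full}
For $A$ large enough there is an integer $n_*>1$ with the following property. For every stationary solution of \eqref{e:w} and every non-zero $\GG_0$-measurable $v(0)\in\HH'\cap\HH^1$,
\[
\E\log\frac{\|v(n_*T)\|}{\|v(T)\|}\ge\frac\lambda4(n_*-1)T .
\]
\end{prop}

\begin{proof}
Let $X_n=\log\|v(nT)\|$. Call $n\ge n_A+2$ \emph{good} if
\[
X_n\ge X_k+\lambda Tn_A/2\qquad\text{for some }k\in[n-n_A,n-1].
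\]
We claim that $n$ is good with high probability, uniformly in $n$ and $v(0)$.

The covectors $J^*_{kT,nT}e_i$ are $\FF^+_{kT}$-measurable. Apply Proposition~\ref{p:reg} with $K=A$ to each of the $6n_A$ covectors with $e_i\in\TT$ and $n-n_A\le k<n$. The condition on $\Lambda$ holds with high probability by Proposition~\ref{p:freq}. By Proposition~\ref{p:grow} and stationarity, one of these covectors, $p$, lies in $\CC$ and has norm at least $e^{\lambda Tn_A}$. Then
\[
\|v(nT)\|\ge|\scal{e_i,v(nT)}|=|\scal{p,v(kT)}|\ge A^{-C_*}e^{\lambda Tn_A}\|v(kT)\| .
\]
Since $n_A\gg\log A$, this proves the claim. Thus $\Prob(n\text{ is not good})\lesssim A^{-c}$ for some $c>0$.

Now start from $n$ and move backwards. From a good index, jump to the corresponding $k$. From any other index, move back by one. Stop on reaching $[2,n_A+1]$. With $D_j=|X_j-X_{j-1}|$, this gives
\[
X_n-X_1\ge\frac{\lambda T}2(n-n_A-1)-\sum_{j=2}^{n_A+1}D_j-\sum_{j=n_A+2}^n\mathbf 1_{j\text{ not good}}\Bigl(D_j+\frac{\lambda T}2\Bigr).
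\]
By \eqref{e:log} and Proposition~\ref{p:freq}, $\|D_j\|_{L^2(\Prob)}\lesssim A^{2\theta}$ for $j\ge2$. Take $\theta<c/4$. Each term of the last sum then has expectation $O(A^{2\theta-c/2})$, which is less than $\lambda T/8$ for large $A$. Fixing such an $A$ and taking $n=n_*$ large completes the proof.
\end{proof}

\subsection{Finitely many modes}

\begin{proof}[Proof of the main theorem]
Fix $A$ and $n_*$ as in Proposition~\ref{p:full}. Let $\sigma^M$ be any diagonal operator whose coefficients satisfy
\[
|q_k^M-q_k|<q_k/M\ \text{ for }\ell_k\le M,\qquad q^M_k=0\ \text{ for }\ell_k>M .
\]
Let $(\xi^M,w^M)$ be a stationary solution of \eqref{e:w} with $\sigma^M$ in place of $\sigma$. Then $\omega^M=2A\xi^Mx_3+w^M$ is a stationary solution of \eqref{e:NS}. As $\sigma^M$ varies, the coefficients in \eqref{e:NS} range over a non-empty open set. They satisfy the hypotheses of Theorem~\ref{t:high} with a constant that does not depend on $M$. We show that, for $M$ large, every such noise has a unique stationary measure and $\lambda_1\ge\lambda/5$. Since $\lambda$ is arbitrary, this proves the theorem.

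\textit{Uniqueness.} This is the usual asymptotic coupling argument \cite{HMS,GMR}. Let $\omega$ be a solution. Let $\omega'$ solve the same equation from another initial condition, with the extra drift $-\mu_M\Pi_{\le M}(\omega'-\omega)$. By \eqref{e:bil},
\[
\frac d{dt}\|\omega'-\omega\|^2\le\bigl(-\mu_M+C\|\omega\|_1^2\bigr)\|\omega'-\omega\|^2 .
\]
By \eqref{e:ens}, the long-time average of $\|\omega\|_1^2$ is almost surely bounded by a constant independent of $M$. For large $M$ the difference therefore decays exponentially. The extra drift lies in the range of the noise and is almost surely square integrable, so the law of $\omega'$ is absolutely continuous with respect to that of a true solution. By \cite[Thm~1.1]{HMS}, such a coupling for all pairs of initial conditions implies uniqueness.

In particular the stationary measure is ergodic. Since $\log\|J_{0,t}\|\le C\int_0^t\|\omega\|_1^2$, Kingman's theorem shows that $\lambda_1$ is almost surely equal to $\lim t^{-1}\E\log\|J_{0,t}\|$.

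\textit{Growth.} Let $v^M$ be the tangent process started from a fixed unit vector of $E_2$. We claim that, for $M$ large, all such $\sigma^M$ and all $t\ge0$,
\begin{equation}\label{e:final}
\E\log\frac{\|v^M(t+n_*T)\|}{\|v^M(t+T)\|}\ge\frac\lambda5(n_*-1)T .
\end{equation}
Suppose not, and take a sequence $M\to\infty$ with operators $\sigma^M$ and times $t_M$ for which it fails. By Lemma~\ref{l:mom} and Theorem~\ref{t:high}, the triples
\[
\bigl(\xi^M(t_M),\ w^M(t_M),\ v^M(t_M)/\|v^M(t_M)\|\bigr)
\]
are tight in $\R\times\HH^3\times\HH'$. Along a subsequence they converge in law to some $(\xi_0,w_0,v_0)$, with $\|v_0\|=1$ and $v_0\in\HH^1$ almost surely.

We have $\sigma^M\to\sigma$ in the Hilbert--Schmidt norm from $\HH$ to $\HH^3$. On bounded time intervals, the solutions of \eqref{e:w} and \eqref{e:v} depend continuously, in probability, on the initial data and on $\sigma$. Hence the law of $(\xi_0,w_0)$ is stationary for \eqref{e:w} with the noise $\sigma$. Since the limiting tangent vector never vanishes, the logarithms in \eqref{e:final} converge in law to the logarithm in Proposition~\ref{p:full}. They are bounded in $L^2(\Prob)$ by \eqref{e:log} and Theorem~\ref{t:high}, so their expectations converge. This contradicts Proposition~\ref{p:full} and proves \eqref{e:final}.

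Summing \eqref{e:final} over consecutive intervals of length $(n_*-1)T$, and using $\|J_{0,t}\|\ge\|v^M(t)\|$, we conclude that $\lambda_1\ge\lambda/5$.
\end{proof}

\end{document}
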